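\documentclass[10pt,a4paper]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}

\title[Action and linking for arbitrary Reeb flows]{Action and linking for arbitrary Reeb flows in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\link}{\mathrm{link}}
\newcommand{\inter}{\mathrm{int}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\lo}{\mathbf{l}}
\newcommand{\me}{\mathbf{m}}
\newcommand{\sli}{\mathbf{s}}
\newcommand{\cC}{\mathcal{C}}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{claim}{\sc Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
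\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove the action-linking inequalities of Bechara Senior, Hryniewicz and Salom\~ao for every contact form on a closed connected three-manifold, with no equidistribution or genericity hypothesis. The only exception is a flow with exactly two simple periodic orbits, both on the boundary of the surface. As a consequence, every Reeb flow on a closed connected three-manifold has two or infinitely many simple periodic orbits. The main tool is a count of holomorphic curves in a Dehn filling of very large volume.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to remove the equidistribution hypothesis from the main theorem of~\cite{BHS}. That theorem finds periodic Reeb orbits that cross a given Seifert surface at least as often as the Liouville average, and others that cross it at most as often, up to an arbitrarily small error. It assumes that periodic orbits approximate the Liouville measure. We show that the inequalities hold whenever there is a periodic orbit off the boundary of the surface, and we determine the flows for which there is none.

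The main result is Theorem~\ref{thm_main}, which splits into Theorems~\ref{thm_A} and~\ref{thm_B}. Earlier work is discussed in subsection~\ref{ssec_disc}. In section~\ref{sec_approx} we simplify the flow near a periodic orbit, and in section~\ref{sec_fill} we replace the orbit by an integrable solid torus. Theorems~\ref{thm_A} and~\ref{thm_B} are proved in sections~\ref{sec_A} and~\ref{sec_B}.

\subsection{Set-up and main results}

Throughout, $\lambda$ is a smooth contact form on a closed connected $3$-manifold $M$, with Reeb vector field $X$, contact structure $\xi$ and volume $\vol(\lambda)=\int_M\lambda\wedge d\lambda>0$. The period of a periodic orbit $\gamma$ is denoted by $T(\gamma)$.

Let $L$ be a finite, possibly empty, union of simple periodic orbits $\gamma_j$ with periods $T_j$, and set $N=M\setminus L$. A framing of $\gamma_j$ determines a longitude $\lo_j$, a positive meridian $\me_j$, and a transverse rotation number $\theta_j\in\R$. The classes
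\[
\bb_j=\frac{\lo_j+\theta_j\me_j}{T_j},\qquad \hh=\frac{1}{\vol(\lambda)}\sum_jT_j\me_j
\]
in $H_1(N;\R)$ do not depend on the framings. Let $\mathcal K(L)\subset H_1(N;\R)$ be the closed convex hull of the classes $[\gamma]/T(\gamma)$ of all periodic orbits $\gamma\subset N$.

\begin{theorem}\label{thm_main}
Either $\lambda$ has exactly two simple periodic orbits and $L$ is their union, or $\mathcal K(L)$ contains $\hh$ and every $\bb_j$.
\end{theorem}

As in~\cite{BHS}, an adapted Seifert surface is an embedded compact connected oriented surface $\Sigma\subset M$ whose boundary consists of periodic orbits. If $T(\Sigma)=\int_\Sigma d\lambda$ is not zero, one sets
\[
\rho(\gamma,\Sigma)=\frac{\inter(\gamma,\Sigma)\,\vol(\lambda)}{T(\gamma)\,T(\Sigma)}
\]
for periodic orbits $\gamma\subset M\setminus\partial\Sigma$. Take $L=\partial\Sigma$. By Stokes' theorem, the intersection number of $\hh$ with $\Sigma$ is $T(\Sigma)/\vol(\lambda)$. This is the Liouville average computed by the Action-Linking Lemma of~\cite{BHS}. We obtain the following.

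\begin{corollary}\label{cor_surface}
Let $\Sigma$ be an adapted Seifert surface with $T(\Sigma)\neq0$. Unless $\lambda$ has exactly two simple periodic orbits and both lie in $\partial\Sigma$,
\[
\inf_{\gamma\subset M\setminus\partial\Sigma}\rho(\gamma,\Sigma)\leq1\leq\sup_{\gamma\subset M\setminus\partial\Sigma}\rho(\gamma,\Sigma).
\]
\end{corollary}

On $S^3$ write $\rho(\gamma_0,\gamma)=\link(\gamma_0,\gamma)\vol(\lambda)/(T(\gamma_0)T(\gamma))$, and let $\rot_0$ be the rotation number in the Seifert framing. The case of a knot gives the next statement.

\begin{corollary}\label{cor_sphere}
For every contact form on $S^3$ and every periodic orbit $\gamma_0$, both $1$ and $\rot_0(\gamma_0)\vol(\lambda)/T(\gamma_0)^2$ lie between the infimum and the supremum of $\rho(\gamma_0,\gamma)$ over periodic orbits $\gamma\subset S^3\setminus\gamma_0$.
\end{corollary}

This answers Questions~4 and~5 of~\cite{BHS}. It also shows that the enlarged systolic interval of~\cite[Remark~1.4]{BHS} always equals the systolic interval. If there are only finitely many simple periodic orbits, we can take $L$ to be their union. Then $\mathcal K(L)$ is empty, and we get the two or infinity conjecture.

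\begin{corollary}\label{cor_two}
Every contact form on a closed connected $3$-manifold has either two or infinitely many simple periodic Reeb orbits.
\end{corollary}

For $y\in H^1(N;\R)$ set $\kappa(y)=\inf y([\gamma])/T(\gamma)$, where $\gamma$ ranges over the periodic orbits in $N$ and $\inf\emptyset=+\infty$. A class $\mathbf v$ lies in $\mathcal K(L)$ if and only if $y(\mathbf v)\geq\kappa(y)$ for all $y$. Hence Theorem~\ref{thm_main} follows from the next two statements.

\begin{theorem}\label{thm_A}
For every $y$ we have $y(\hh)\geq\min\{\kappa(y),\min_jy(\bb_j)\}$.
\end{theorem}

\begin{theorem}\label{thm_B}
If $\min_jy(\bb_j)<\kappa(y)$ for some $y$, then $\lambda$ has exactly two simple periodic orbits and $L$ is their union.
\end{theorem}

\begin{remark}
The exception is necessary, since in that case $N$ contains no periodic orbit. Irrational ellipsoids show that the constant $1$ is optimal. They also show that the further conclusion of~\cite[Theorem~1.9]{BHS}, that the relevant orbits accumulate on a set of positive measure, fails without a hypothesis. We do not treat manifolds with boundary, which are allowed in~\cite{BHS}. Nor do we decide whether the values of $\rho$ are dense in an interval; see~\cite{ACPS} for progress in the case of disk maps.
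\end{remark}

\subsection{Discussion about earlier results}\label{ssec_disc}

The hypothesis of~\cite{BHS} holds for Anosov Reeb flows and, by Irie's theorem~\cite{Irie}, for $C^\infty$-generic ones. The closest result without genericity is due to Hutchings~\cite{freq}. He proves $\sup\rho\geq1$ when the interior of $\Sigma$ is positively transverse to the flow and the flow is a rigid rotation near $\partial\Sigma$. His supremum includes the boundary orbits, with the values given by the classes $\bb_j$. Theorem~\ref{thm_A} removes both assumptions and gives both inequalities, and Theorem~\ref{thm_B} removes the boundary orbits. For surface maps, the corresponding results on mean action begin with~\cite{mean,weiler}. For the disk, the boundary hypotheses were removed by Pirnapasov~\cite{Pir} and Bramham and Pirnapasov~\cite{BP}.

Corollary~\ref{cor_two} was known for nondegenerate forms, by Colin, Dehornoy and Rechtman~\cite{CDR}. It was also known when $c_1(\xi)$ is torsion, by Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu~\cite{CGHHL}. The general case is listed as open in~\cite{survey}.

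Several of our ideas are borrowed. Differentiating the Weyl law along a deformation that adds intersection numbers to periods is the strategy of~\cite{freq}. The numbers $g_j$ below are a version of the knot filtration of~\cite{mean}. Using the $J_0$ index to find cylinders and surfaces of section goes back to~\cite{HT,CGHP}. Our fillings are contact cuts~\cite{Lerman}, and play a role similar to the collars in~\cite{Pir,BP}. The averaging in section~\ref{sec_approx} is in the spirit of the normal form of~\cite{AB}.

The new point is the use of the fillings. In a filling that carries almost all of the volume, the Weyl law forces the multiplicity of the core orbit to take almost every possible value. The fillings also bound relative Chern numbers by energy, which makes a torsion hypothesis unnecessary.

\section{The Approximation Lemma}\label{sec_approx}

Near each $\gamma_j$ fix coordinates $(t,z)\in\R/\Z\times\D$. Write $\varrho=\pi|z|^2$ and $\vartheta=\arg z/2\pi$. By Martinet's neighbourhood theorem and a rescaling of $z$, we can arrange that
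\[
\lambda=H\,dt+\varrho\,d\vartheta,\qquad H=T_j+O(|z|^2).
\]
After a $t$-dependent linear symplectic change of $z$, the linearised flow is $e^{2\pi i\theta_jt}e^{tB}$. Here $B\in\mathfrak{sl}(2,\R)$ is nilpotent or hyperbolic, and $B=0$ unless $2\theta_j\in\Z$.

Call $\gamma_j$ \emph{isolated} if no sequence of periodic orbits in $N$ with bounded periods converges to a cover of $\gamma_j$. Given such a sequence, its rescaled $z$-components subconverge to a non-zero periodic solution of the linearised equation. So if $\gamma_j$ is not isolated, then $\theta_j$ is rational, $B$ is nilpotent, and $\bb_j\in\mathcal K(L)$.

\begin{lemma}[Approximation Lemma]\label{lem_approx}
There are a constant $C_0$ and nondegenerate contact forms $\lambda_n$ on $M$ with the following properties.
\begin{itemize}
\item[(i)] $\lambda_n\to\lambda$ in $C^1(M)$ and in $C^\infty_{\rm loc}(N)$. On a fixed neighbourhood of each $\gamma_j$ we have $|i_{\partial_t}d\lambda_n|\leq C_0|z|$.
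\item[(ii)] On a neighbourhood of $\gamma_j$ depending on $n$, we have $\lambda_n=(T_{j,n}-\theta_{j,n}\varrho)dt+\varrho\,d\vartheta$. Here $\theta_{j,n}$ is irrational, $T_{j,n}\to T_j$ and $\theta_{j,n}\to\theta_j$.
\item[(iii)] Every periodic orbit $\gamma'\subset N$ of $\lambda_n$ with period at most $n$ is of one of two kinds.
\begin{itemize}
\item[(a)] It is so close to a periodic orbit $\gamma\subset N$ of $\lambda$ that they are homologous in $N$, and their periods and rotation numbers differ by less than $1/n$.
\item[(b)] It is a \emph{satellite} of some $\gamma_j$ with $\theta_j\in\Q$. This means that it lies near $\gamma_j$ and, for some integer $l\geq1$, it has class $lT_j\bb_j$, period within $1/n$ of $lT_j$, and rotation number within $1$ of $l\theta_j$.
\end{itemize}
\item[(iv)] If $\gamma_j$ is isolated, the orbits of kind (b) near $\gamma_j$ are covers of at most $C_0$ simple positive hyperbolic orbits, whose periods are at most $C_0$.
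\end{itemize}
\end{lemma}

\begin{proof}
We work near one orbit $\gamma$ and drop the index $j$. If $\theta$ is rational, write $\theta=p/q$ in lowest terms; otherwise set $q=1$. For all forms below, trajectories are graphs of solutions of $\dot z=Y_t(z)$ with $|Y_t(z)|\leq C|z|$ and $C$ independent of $n$. Call a trajectory \emph{short} if its $t$-length is at most $\Lambda=2q(n+1)/T$. A short trajectory that comes close to $\gamma$ stays close to it. We make a succession of changes, each in a much smaller neighbourhood of $\gamma$ than the previous one.

\medskip\noindent{\it Irrational rotation number.} Suppose that a form equals
\begin{equation}\label{eq_almost}
(T'-\theta'\varrho)dt+\varrho\,d\vartheta+O(|z|^3)dt+O(|z|^2)dz
\end{equation}
near $\gamma$, with $\theta'\notin\Q$. Cut off the error terms in $\{|z|\leq r\}$. Both the form and $Y$ change by $O(r)$ in $C^1$. All covers of $\gamma$ are nondegenerate, so for small $r$ no other short periodic orbit meets $\{|z|\leq r\}$. This settles the case $\theta\notin\Q$. In the other cases it is enough to reach~\eqref{eq_almost}.

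\medskip
From now on $\theta=p/q$. In the coordinate $w=e^{-2\pi i\theta t}z$ on $\R\times\D$ we have
\[
\lambda=(T+Q(w)+O(|w|^3))dt+\lambda_0,
\]
where $\lambda_0$ is the radial primitive of the area form and $Q$ is the quadratic Hamiltonian of $B$. All constructions will be invariant under the deck transformation $(t,w)\mapsto(t+1,e^{-2\pi i\theta}w)$. If $B$ is nilpotent, take $\epsilon\ll1/\Lambda$ and choose an invariant Euclidean norm in which $\|B\|<\epsilon$. We use this norm for the next two cut-offs and for estimates involving~$\epsilon$.

\medskip\noindent{\it Non-isolated orbits.} Multiply $Q+O(|w|^3)$ by a cut-off function $\chi$ that vanishes for $|w|\leq r/2$ and equals $1$ for $|w|\geq r$. Then add a tiny multiple of $\varrho$, cut off inside $\{\chi=0\}$, to obtain~\eqref{eq_almost}. The new vector field vanishes at $0$ and is $O(\epsilon)$-Lipschitz near $0$. A short trajectory meeting $\{|w|\leq r\}$ therefore moves by a small fraction of $|w|$, and its linearised flow stays near the identity. If it is a periodic orbit in $N$, it is a satellite.

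The bound in (i) is not affected by the choice of norm. Indeed, if $Q=cw_2^2$, take the norm $(R^{-2}w_1^2+R^2w_2^2)^{1/2}$ with $R$ large. On the support of $d\chi$ we have $|w_2|\leq r/R$ and $|d\chi|=O(R/r)$ in the original coordinates, so $Q\,d\chi=O(|w_2|)$.

\medskip\noindent{\it Isolated orbits.} We first make the flow autonomous near $\gamma$.

\begin{claim}\label{cl_auto}
There are coordinates $(t,x)$ with $x=w+O(|w|^2)$, a function $S(x)$ and a $1$-form $\sigma=\lambda_0+O(|x|^2)dx$, all independent of $n$, with the following properties. Both $S$ and $\sigma$ are invariant under the rotation of order $q$, and $0$ is an isolated critical point of $S$ with $S(0)=0$. One can change $\lambda$ in an arbitrarily small neighbourhood of $\gamma$, with a $C^1$-small change, so that it equals $(T+S)dt+\sigma$ near $\gamma$ and no short periodic orbit in $N$ meets this neighbourhood.
\end{claim}

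\begin{proof}[Proof of Claim~\ref{cl_auto}]
If $B$ is hyperbolic, take $x=w$, $S=Q$, $\sigma=\lambda_0$, and cut off the cubic terms. The new field is $Bw+O(|w|^2)$. A suitable quadratic form increases strictly along its non-zero trajectories near $0$.

Let $B$ be nilpotent. For a trajectory $w(\cdot)$ define
\[
x(t)=\frac1q\int_{-q/2}^{q/2}w(t+u)\,du .
\]
Since $B^2=0$, this defines coordinates with $x=w+O(|w|^2)$. In these coordinates $\dot x=V_t(x)$, where
\[
V_t(x(t))=\frac{w(t+q/2)-w(t-q/2)}{q},\qquad V_t(x)=Bx+O(|x|^2).
\]
As $\gamma$ is isolated, $V_t$ vanishes near $0$ only at $0$. The vector field in the coordinate $w$ is $q$-periodic in $t$ and $2\epsilon$-Lipschitz near $0$. Hence $|\frac{d}{dt}V_t(x(t))|\leq2\epsilon|V_t(x(t))|$. Since $V_t$ is also $2\epsilon$-Lipschitz, we get $|\partial_tV_t|\leq4\epsilon|V_t|$, and so
\begin{equation}\label{eq_cone}
V_t(x)=V_0(x)+O(\epsilon|V_0(x)|).
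\end{equation}

Write $\lambda=(T+h_t(x))dt+\sigma_t$. Let $S$ and $\sigma$ be the averages of $h_t$ and $\sigma_t$ over $t\in\R/q\Z$, and put $\bar\lambda=(T+S)dt+\sigma$. We have $d\lambda=\omega_t+(i_{V_t}\omega_t)\wedge dt$ with $\omega_t=(1+O(|x|))d\lambda_0$, and $dS$ is the average of $i_{V_t}\omega_t$. By~\eqref{eq_cone}, $dS=i_{V_0}d\lambda_0+O(\epsilon|V_0|)$ near $0$. In particular the critical point of $S$ is isolated.

Let $F=O(|x|^3)$ be the $t$-primitive of $h_t-S$ with mean zero. Then $\lambda-\bar\lambda=\eta+dF$ with $\eta=O(|x|^2)dx$. With $\chi=\chi(x)$ a cut-off at radius $r$ as before, replace $\lambda$ by $\bar\lambda+\chi\eta+d(\chi F)$. This is a change of size $O(r)$ in $C^1$. The differential of the new form is
\[
(1-\chi)d\bar\lambda+\chi\,d\lambda+d\chi\wedge\eta ,
\]
and the last term is $O(r)$ times the area form. So the new vector field is again $V_0+O(\epsilon|V_0|)$. Along a short trajectory near $0$, the vector $V_0(x(t))$ changes by a small fraction of its length. If $x\neq0$, the velocity therefore stays in an open half-plane, and the trajectory does not close. A periodic orbit in $M$ closes in the coordinate $x$ after at most $q$ iterations, which is allowed for in $\Lambda$.
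\end{proof}

\begin{claim}\label{cl_saddle}
One can change $S$ in an arbitrarily small neighbourhood of $0$ into an invariant function $S'$ with $|dS'|\leq C|x|$, where $C$ is independent of $n$, such that:
\begin{itemize}
\item $S'={\rm const}+\epsilon'|x|^2$ near $0$, with $\epsilon'$ tiny and $\theta-\epsilon'/\pi$ irrational;
\item the other critical points are $1-{\rm ind}(\nabla S,0)$ nondegenerate saddles;
\item the Hamiltonian flow of $S'$ for $d\sigma$ has no short non-constant closed trajectory meeting the neighbourhood.
\end{itemize}
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl_saddle}]
By Sard's theorem there are arbitrarily small $r<r'<2r$ such that all circles with radii in $[r,r']$ are transverse to $\{S=0\}$. For small $\delta$, the forms $dS$ and $d|x|$ are independent on $\{r\leq|x|\leq r',\ |S|\leq3\delta\}$. Let $W$ be the component of $0$ in $\{|x|\leq r,\ |S|\leq\delta\}$. Its boundary consists of level curves $S=\pm\delta$ and of circular arcs along which $S$ runs monotonically from $-\delta$ to $\delta$. By symmetry we may assume that the level $+\delta$ occurs.

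Remove from $W$ a small round disk about $0$, assign the level $-\delta$ to its boundary, and divide by the rotation of order $q$. We get a connected cobordism between non-empty ends, which is a product along the sides. By cancelling critical points of index $0$ and $2$ as in~\cite[Theorem~8.1]{Milnor}, we find on it a Morse function with only saddles which agrees with $S$ near $\partial W$. Lift this function and extend it radially over the small disk. The result is an invariant function $S_1$ that equals $S$ outside a compact subset of the interior of $W$, equals ${\rm const}+|x|^2$ near $0$, and has only saddles as further critical points. Their number is given by the Poincar\'e--Hopf theorem.

We now gain control of the gradient. Take $u=u(|x|)\in[0,1]$ equal to $1$ for $|x|\leq r$ and to $0$ for $|x|\geq r'$. Take $\psi$ supported in $[-3\delta,3\delta]$ with $|\psi'|\leq1$ and $\psi(s)=s$ on $[-\delta,\delta]$. For small $c>0$ set
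\[
S_2=S-(1-c)\,u\,\psi(S)+c\,(S_1-S).
\]
On $W$ we have $S_2=cS_1$. Outside $W$,
\[
dS_2=\bigl(1-(1-c)u\psi'(S)\bigr)dS-(1-c)\psi(S)\,du\neq0 .
\]
Moreover $|dS_2|\leq2|dS|+3\delta|du|+c|d(S_1-S)|\leq C|x|$, if first $\delta$ and then $c$ are small.

A non-constant closed trajectory of $S_2$ encloses critical points of total index $1$. So it encloses $0$ and no saddle. By Claim~\ref{cl_auto} the short ones meet $\{|x|\leq r'\}$, hence they stay close to $0$. They cannot accumulate on a saddle. Therefore they lie in the interior of a small disk $\Delta$ which is bounded by a closed trajectory and has $0$ as its only critical point. On $\Delta$ replace $S_2$ by $f\circ S_2$, where $0<f'\leq1$, where $f$ is the identity near $S_2(\partial\Delta)$, and where $f'$ is a suitable tiny constant outside a small neighbourhood of that value. The closed trajectories are slowed down, and none remains short.
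\end{proof}

The form $(T+S')dt+\sigma$ satisfies~\eqref{eq_almost}. The short periodic orbits that we have created in $N$ come from the saddles. Each orbit of saddles under the rotation gives one simple positive hyperbolic satellite, with $l=q$. The number of these does not depend on $n$.

In all cases, the form now has an invariant neighbourhood of $L$ in which the only simple periodic orbits are the $\gamma_j$. A generic $C^\infty$-small perturbation supported outside it makes the form nondegenerate. If the perturbation is small enough, (iii) and (iv) follow by compactness of the set of orbits of bounded period, and by persistence of the hyperbolic satellites.
\end{proof}

\section{Fillings}\label{sec_fill}

Consider a contact form on $N$ which near $\gamma_j$ equals $P+\varrho\nu$. Here $\nu=d\vartheta-\theta'dt$ with $\theta'\notin\Q$, and $P$ is a combination of $dt$ and $d\vartheta$ with constant coefficients and $P(\partial_t+\theta'\partial_\vartheta)>0$. We identify constant vector fields on the $(t,\vartheta)$-torus with homology classes. Let $\mu$ be a primitive integral class with $P(\mu)>0$ and $\nu(\mu)>0$.

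Extend the form by the same formula to $-P(\mu)/\nu(\mu)\leq\varrho\leq0$, and collapse the circles of class $\mu$ on the last torus. This attaches a solid torus to $N$, which we call a \emph{tube}. Choose coordinates $(t',\vartheta')$ on the torus with $\partial_{\vartheta'}=\mu$ and $dt'\wedge d\vartheta'=dt\wedge d\vartheta$, and set $\varrho'=P(\mu)+\varrho\,\nu(\mu)$. The tube is $\{0\leq\varrho'\leq a\}$, with the smooth contact form
\begin{equation}\label{eq_tube}
(\tau-\varphi\varrho')dt'+\varrho'd\vartheta',\qquad a=P(\mu),\quad\tau=\frac{P(\partial_t+\theta'\partial_\vartheta)}{\nu(\mu)},\quad\varphi\notin\Q .
\end{equation}
Its volume is $a\tau$. Its only simple periodic orbit is the \emph{core}, which is elliptic with period $\tau$ and rotation number $\varphi$.

Fix classes $\mu_j=u_j\lo_j+v_j\me_j$, primitive on the respective tori, with $u_j>0$ and $v_j>u_j\theta_j$. Let $M'$ be the closed manifold obtained by filling along them. Represent $y\in H^1(N;\R)$ by a closed form $\beta$ with constant coefficients in $dt,d\vartheta$ near $L$. By Lemma~\ref{lem_approx}(i), $\beta$ is uniformly bounded on the Reeb fields of the $\lambda_n$ and of their convex combinations, for large $n$. So there is $s_0>0$ such that $\lambda_n+s\beta$ can be filled for all $s\in[0,s_0]$ and all large $n$. Call the resulting nondegenerate contact form $\lambda_{n,s}$.

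Let $\bb_{j,n}=(\lo_j+\theta_{j,n}\me_j)/T_{j,n}$. To the core $\zeta_j$ of the $j$-th tube of $\lambda_{n,0}$ we assign the class $[\zeta_j]=T(\zeta_j)\bb_{j,n}\in H_1(N;\R)$. With this convention $\lambda_{n,s}$ has the same periodic orbits as $\lambda_{n,0}$, with periods $T(\gamma)+s\,y([\gamma])$. By Stokes' theorem $\int_N\beta\wedge d\lambda_n=\sum_jT_{j,n}y(\me_j)$. Hence $\vol(\lambda_{n,s})$ converges to
\begin{equation}\label{eq_V}
V(s)=\vol(\lambda)+s\sum_jT_jy(\me_j)+\sum_j\frac{\bigl(u_jT_j+sy(\mu_j)\bigr)\,T_j\bigl(1+sy(\bb_j)\bigr)}{v_j-u_j\theta_j}.
\end{equation}

We use embedded contact homology (ECH) with $\Z/2$ coefficients~\cite{notes}. An orbit set $\alpha$ is a finite sum of simple periodic orbits with positive integer multiplicities, and its action is its total period $T(\alpha)$. On any closed connected contact $3$-manifold there is a class $\Gamma\in H_1$ such that $c_1(\xi)+2{\rm PD}(\Gamma)$ is torsion. For such $\Gamma$ the following facts hold~\cite{CGH,CGHR}.
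\begin{itemize}
\item[(E1)] There are non-zero homogeneous classes $\sigma_0,\sigma_1,\dots$ in the ECH of class $\Gamma$ with $U\sigma_{K+1}=\sigma_K$.
\item[(E2)] For every contact form $\lambda'$ defining $\xi$, the spectral invariant $c_K(\lambda')$ of $\sigma_K$ is the action of an orbit set of class $\Gamma$. If $\lambda'$ is nondegenerate, $\sigma_K$ is represented by a cycle whose generators have action at most $c_K(\lambda')$.
\item[(E3)] $e^{\min f}c_K(\lambda')\leq c_K(e^f\lambda')\leq e^{\max f}c_K(\lambda')$.
\item[(E4)] (Weyl law) $c_K(\lambda')^2/2K\to\vol(\lambda')$ as $K\to\infty$.
\end{itemize}

\begin{lemma}\label{lem_weyl}
Given $\epsilon>0$, there are $n_0$ and choices of the classes $\sigma_K$ for the forms $\lambda_{n,s}$, $n\geq n_0$, with the following properties. The numbers $c_K(\lambda_{n,s})$ are continuous in $s$, and for fixed $K$ they are bounded in $n$ and $s$. For each $s$, if $K$ is large enough, then
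\[
\bigl|c_K(\lambda_{n,s})^2/2K-V(s)\bigr|<\epsilon\qquad\text{for all }n\geq n_0 .
\]
\end{lemma}

\begin{proof}
Fill the forms $(1-u)\lambda_{n_0}+u\lambda_n+s\beta$, $u\in[0,1]$. After reparametrising $\varrho$ in the tubes, they give a smooth family of contact forms on $M'$. Evaluate the $u$-derivative of this family on the Reeb field. On $N$ the result is $O(\|\lambda_n-\lambda_{n_0}\|_{C^0})$. In a tube it is $O(|T_{j,n}-T_{j,n_0}|+|\theta_{j,n}-\theta_{j,n_0}|)$, because the reparametrisation only contributes a multiple of $\nu$, which vanishes on the Reeb field.

This quantity is the logarithmic derivative of the conformal factor in Gray's theorem. Transport a sequence $\sigma_K$ for $\lambda_{n_0,0}$ by the Gray isotopies of the family in $(u,s)$. By (E3), the ratio $c_K(\lambda_{n,s})/c_K(\lambda_{n_0,s})$ is as close to $1$ as we like, uniformly in $K$, $s$ and $n\geq n_0$, provided $n_0$ is large. Now apply (E4) to $\lambda_{n_0,s}$.
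\end{proof}

\section{Proof of Theorem~\ref{thm_A}}\label{sec_A}

Let $\kappa$ be a real number smaller than $\kappa(y)$ and than all $y(\bb_j)$. We must show that $y(\hh)\geq\kappa$. Use the fillings $\mu_j=\lo_j+v\me_j$ with $v$ large. Decrease $s_0$ so that $1+s_0\kappa>0$ and so that the periods for $\lambda_{n,s}$ and $\lambda_{n,0}$ differ by a factor of at most $2$.

Fix $K$. By Lemma~\ref{lem_approx}, if $n$ is large then every orbit set $\alpha$ of $\lambda_{n,0}$ of action at most $2\max_sc_K(\lambda_{n,s})$ satisfies $y([\alpha])\geq\kappa T(\alpha)$. There are finitely many such $\alpha$. For each of them the function
\[
s\mapsto\frac{T(\alpha)+s\,y([\alpha])}{1+s\kappa}
\]
is non-decreasing. By (E2), the continuous function $c_K(\lambda_{n,s})/(1+s\kappa)$ agrees with one of these functions at every $s$. So it is non-decreasing too, and $c_K(\lambda_{n,s})\geq(1+s\kappa)c_K(\lambda_{n,0})$.

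Lemma~\ref{lem_weyl} now gives $V(s)\geq(1+s\kappa)^2V(0)$, and hence $V'(0)\geq2\kappa V(0)$. As $v\to\infty$, formula~\eqref{eq_V} gives
\[
V(0)\to\vol(\lambda),\qquad V'(0)\to2\sum_jT_jy(\me_j)=2\vol(\lambda)\,y(\hh).
\]
Therefore $y(\hh)\geq\kappa$. \qed

\section{Proof of Theorem~\ref{thm_B}}\label{sec_B}

\subsection{Preparations}

Let $\kappa=\min_jy(\bb_j)<\kappa(y)$. Call $\gamma_j$ \emph{low} if $y(\bb_j)=\kappa$. A low component is isolated, since $\bb_j\notin\mathcal K(L)$.

We may add any periodic orbit $\gamma\subset N$ to $L$. The class $y$ vanishes on its meridian, so $y$ takes the value $y([\gamma])/T(\gamma)>\kappa$ on the new class $\bb$. Thus the hypothesis and the set of low components are unchanged. Add the orbits of an orbit set of class $\Gamma$, given by (E2). Then $c_1(\xi)$ is torsion on $N$, so some tensor power of $\xi$ is trivial on $N$. If $\lambda$ has at least three simple periodic orbits, add more orbits so that $L$ has at least three components. It now suffices to prove:
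\begin{center}
\emph{$L$ has exactly two components, and both are low.}
\end{center}

Label the components so that $\gamma_1$ is low, and so that $\theta_1$ is rational if some low component has rational rotation number. Fix $\mu_j$ for $j\neq1$. Take $\mu_1=u\lo_1+v\me_1$, where $u$ is a large prime, $u$ does not divide $v$, and $1<v-u\theta_1\leq3$.

We choose first $u$, then $K$, then $n$, each sufficiently large in terms of the previous ones. \emph{The letter $C$ and the symbol $O(\cdot)$ denote bounds independent of $u$, $K$ and $n$.} The symbol $o(1)$ refers to $n\to\infty$.

Put $\lambda'=\lambda_{n,0}$. Let $a_j,\tau_j,\varphi_j$ be the constants~\eqref{eq_tube} of the $j$-th tube. We omit the index when $j=1$. Then $a=uT_{1,n}$ is large, $1/C\leq\tau\leq C$, and
\begin{equation}\label{eq_mu}
\mu_1=a\,\bb_{1,n}+\nu(\mu_1)\,\me_1,\qquad1\leq\nu(\mu_1)\leq4 .
\end{equation}
By Lemma~\ref{lem_weyl} there is a constant $V_0>0$, independent of $u$, such that
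\begin{equation}\label{eq_Lambda}
c_K(\lambda')\leq\Lambda:=\sqrt{2K(a\tau+V_0)} .
\end{equation}
Set $H=\Lambda/a$. We take $K$ so large that $H\geq a$.

From now on all orbits and orbit sets have action at most $\Lambda$. Define
\[
E(\alpha)=y([\alpha])-\kappa T(\alpha).
\]
The cores of low components are called \emph{low cores}. An orbit is called \emph{high} if it is neither a cover of a low core nor a satellite of a low component. By Lemma~\ref{lem_approx} there are constants $\delta,t_0>0$, independent of $u,K,n$, such that all periods are at least $t_0$ and
\begin{equation}\label{eq_E}
\delta T(\gamma)\leq E(\gamma)\leq CT(\gamma)\ \text{ if $\gamma$ is high},\qquad E(\gamma)=o(1)\ \text{ otherwise.}
\end{equation}

\subsection{Holomorphic curves}

Choose a generic $\lambda'$-compatible almost complex structure on $\R\times M'$. We make these choices so that, on compact subsets of $\R\times N$, they converge smoothly to a fixed $\lambda$-compatible structure as $n\to\infty$. Define the $U$ map using a point of the first tube that is not on the core. The currents that it counts are called $U$-curves. We need the following facts; see~\cite[sections~2 and~3]{CGHP} and~\cite{notes}.
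\begin{itemize}
\item[(U1)] In an ECH generator, hyperbolic orbits have multiplicity one. A holomorphic current $\cC$ between generators with ECH index $I(\cC)=2$ is the sum of trivial cylinders and an embedded curve $Z$ of Fredholm index $2$. For a $U$-curve, $Z$ is irreducible and passes through the base point.
\item[(U2)] Suppose that $Z$ has exactly one positive end at covers of a given orbit with rotation number $\varphi$, and that its multiplicity is $l$. Then $\gcd(l,\lfloor l\varphi\rfloor)=1$. For a negative end, $\gcd(l,\lceil l\varphi\rceil)=1$.
\item[(U3)] For a $U$-curve, $J_0(\cC)=2\,{\rm genus}(Z)-2+\sum(\text{weights})$. There is one weight for each simple orbit and each sign at which $Z$ has $k\geq1$ ends. It equals $2k$ if $\cC$ contains the trivial cylinder over the orbit, and $2k-1$ otherwise.
\item[(U4)] If $\cC$ goes from $\alpha_+$ to $\alpha_-$, then $I(\cC)-J_0(\cC)=2c(\cC)+{\rm CZ}(\alpha_+)-{\rm CZ}(\alpha_-)$. Here $c$ is the relative Chern number, and ${\rm CZ}(\sum k_i\alpha_i)$ is the sum of the Conley--Zehnder indices of the covers $\alpha_i^{k_i}$.
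\item[(U5)] (\cite[Proposition~3.2]{CGHP}) Let $Z$ be a holomorphic cylinder of index $2$ whose ends are at covers of two distinct elliptic orbits and satisfy the conditions in (U2). Suppose that its component of the moduli space consists of embedded curves and is compact modulo translations. Then $Z$ projects to a global surface of section.
\end{itemize}

Let $\cC$ be any holomorphic curve or current from $\alpha_+$ to $\alpha_-$. Let $a_jg_j$ be its $d\lambda'$-area over the $j$-th tube, and write $g=g_1$. Let $e$ be its $d\lambda'$-area over the complement of the first tube. These numbers are non-negative, and
\[
T(\alpha_+)-T(\alpha_-)=ag+e,\qquad g_j\leq Ce\quad(j\neq1).
\]
A curve that is not a cover of a trivial cylinder has $g_j>0$ if it enters the interior of the $j$-th tube.

Let $d_j$ be the multiplicity of $\zeta_j$ in $\alpha_+$ minus that in $\alpha_-$. Intersect $\cC$ with a generic torus $\{\varrho'={\rm const}\}$ in the $j$-th tube, and orient the intersection as the boundary of the inner part. Its class $\sli_j$ in the homology of the torus does not depend on $\varrho'$. Since $dt'$ is closed on the tube, $dt'(\sli_j)=-d_j$. By Stokes' theorem and~\eqref{eq_tube}, the area of the inner part is $\varrho'\,(d\vartheta'-\varphi_jdt')(\sli_j)$. Hence
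\begin{equation}\label{eq_slice}
\sli_j=g_j\mu_j-d_j\tau_j\bb_{j,n},\qquad g_j\equiv d_j\varphi_j\pmod 1 .
\end{equation}
With~\eqref{eq_mu} this gives
\begin{equation}\label{eq_slice1}
\sli_1=(ag-d_1\tau)\,\bb_{1,n}+g\,\nu(\mu_1)\,\me_1 .
\end{equation}
The part of $\cC$ over $N$ shows that $[\alpha_+]-[\alpha_-]=\sum_jg_j\mu_j$ in $H_1(N;\R)$. By~\eqref{eq_mu}, the number $y(\mu_1)-\kappa a$ is bounded for large $n$. Therefore
\begin{equation}\label{eq_dE}
E(\alpha_+)-E(\alpha_-)=O(g+e).
\end{equation}

We need a similar estimate for the Chern number. Trivialise a power of $\xi$ on $N$. Near $L$ we take the trivialisation to be the coordinate one multiplied by $e^{2\pi i(kt+k'\vartheta)}$, for some integers $k,k'$. This gives rational framings of the orbits in $N$. Frame the cores by the Cartesian coordinates of the tubes. Let $\rot$ and $c$ denote rotation numbers and Chern numbers in these framings. The combination $c(\cC)+\rot(\alpha_+)-\rot(\alpha_-)$ does not depend on the framings.

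Let $w_j$ be the rational cohomology class on the $j$-th torus that measures the winding of $\partial_\varrho$ relative to the trivialisation on $N$. It does not depend on $u$ or $n$. The Cartesian framing of the tube has winding $w_j-d\vartheta'$, so
\[
c(\cC)=-\sum_j(w_j-d\vartheta')(\sli_j)=\sum_j\Bigl(d_j\tau_jw_j(\bb_{j,n})-d_j\varphi_j-g_j\bigl(w_j(\mu_j)-1\bigr)\Bigr).
\]
Define an additive function $R$ on orbit sets by
\[
R(\gamma)=\rot(\gamma)-w_1(\bb_{1,n})T(\gamma)\ \ (\gamma\subset N),\qquad R(\zeta_j)=\tau_j\bigl(w_j(\bb_{j,n})-w_1(\bb_{1,n})\bigr).
\]
Then $R(\zeta_1)=0$. Also $|R(\gamma)|\leq CT(\gamma)$ for all orbits. For orbits of $\lambda$ this holds because $d\vartheta(X)$ and the linearised vector field are bounded, and it passes to $\lambda'$ by Lemma~\ref{lem_approx}(iii). Using~\eqref{eq_mu} once more, we get
\begin{equation}\label{eq_chern}
\begin{aligned}
&c(\cC)+\rot(\alpha_+)-\rot(\alpha_-)\\
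&\quad=R(\alpha_+)-R(\alpha_-)+w_1(\bb_{1,n})(ag+e)-\sum_jg_j\bigl(w_j(\mu_j)-1\bigr)\\
&\quad=R(\alpha_+)-R(\alpha_-)+O(g+e).
\end{aligned}
\end{equation}

\subsection{Counting multiplicities}

By (E1), (E2) and~\eqref{eq_Lambda}, there are generators $\alpha_0,\dots,\alpha_K$ of action at most $\Lambda$ and $U$-curves $\cC_i$ from $\alpha_i$ to $\alpha_{i-1}$. We call $\cC_i$ the $i$-th \emph{step} and denote its non-trivial component by $Z_i$. Let $k_i$ be the multiplicity of $\zeta_1$ in $\alpha_i$, and let $r_i=T(\alpha_i)-k_i\tau$. Define
\[
x_i=k_0\varphi+\sum_{l\leq i}g(\cC_l).
\]
Every $Z_i$ passes through the base point, so $x_i$ is strictly increasing. By~\eqref{eq_slice}, $x_i\equiv k_i\varphi$ modulo $1$. Consider the \emph{blocks}
\[
B_h=\{i:\lfloor x_i\rfloor=\lfloor x_K\rfloor-h\},\qquad h=0,1,2,\dots
\]
Within a block $k_i$ determines $x_i$. Thus \emph{the numbers $k_i$, $i\in B_h$, are pairwise distinct}.

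\begin{claim}\label{cl_segment}
There are indices $i_-<i_+$ such that
\[
i_+-i_-\geq\frac{aH^2}{C},\qquad r_{i_\pm}\leq CH,\qquad\sum_{i_-<i\leq i_+}\bigl(g(\cC_i)+e(\cC_i)\bigr)\leq CH .
\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl_segment}]
If $i\in B_h$ then $x_K-x_i>h-1$. Summing the areas of the steps above $i$ gives
\begin{equation}\label{eq_block}
k_i\tau+r_i+\sum_{l>i}e(\cC_l)\leq\Lambda-a(h-1)=a(H+1-h).
\end{equation}
So only blocks with $h\leq H+1$ occur. A non-empty block has at most $1+\max k_i$ elements. Hence
\[
\Delta_h:=\frac{a(H+1-h)}{\tau}+1-\#B_h\geq0\qquad(0\leq h\leq H+1).
\]
The blocks have $K+1$ elements in total, and by~\eqref{eq_Lambda}
\[
K=\frac{a^2H^2}{2(a\tau+V_0)}\geq\frac{aH^2}{2\tau}-\frac{V_0H^2}{2\tau^2}.
\]
The leading terms cancel, and we obtain
\[
\sum_h\Delta_h\leq\frac{a(H+2)^2}{2\tau}+H+2-K\leq CH^2 .
\]

Choose $h_+\in[0,H/8]$ and $h_-\in[H/2,3H/4]$ with $\Delta_{h_\pm}\leq CH$. These blocks are non-empty when $a$ is large. Let $i_\pm\in B_{h_\pm}$ maximise $k_i$. Then $k_{i_\pm}\geq\#B_{h_\pm}-1$, and~\eqref{eq_block} yields
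\[
r_{i_\pm}+\sum_{l>i_\pm}e(\cC_l)\leq\tau\Delta_{h_\pm}\leq CH .
\]
The sum of all $g(\cC_i)$ is at most $\Lambda/a=H$. Finally, the blocks with $H/8<h<H/2$ lie between $i_-$ and $i_+$. They have at least $aH^2/(8\tau)-CH^2$ elements in total.
\end{proof}

In what follows we only consider the steps with $i_-<i\leq i_+$.

\begin{claim}\label{cl_other}
Let $C'$ be a constant independent of $u,K,n$. If $u$ is large, then more than $C'H$ of the curves $Z_i$ have an end at a low core other than $\zeta_1$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl_other}]
By~\eqref{eq_E} and Claim~\ref{cl_segment} we have $E(\alpha_{i_+})\leq CH$. By~\eqref{eq_dE}, $E(\alpha_i)\leq CH$ for all $i_-\leq i\leq i_+$. So the high orbits in $\alpha_i$ have total action at most $CH$. The satellites of low components have total action at most $C$, by (U1) and Lemma~\ref{lem_approx}(iv).

Suppose the claim fails. Cut the sequence at every step where $Z_i$ has an end at another low core, and at every change of block. This leaves at most $(C'+C)H$ pieces. Along one piece the multiplicities of the other low cores are constant, and $T(\alpha_i)$ varies by at most $a+CH\leq CH$. Hence $k_i\tau$ varies by at most $CH$. As the $k_i$ are distinct, the piece has at most $CH$ elements. Thus $aH^2/C\leq C(C'+C)H^2$, which is false for large $u$.
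\end{proof}

\begin{remark}
Claim~\ref{cl_other} already shows that there are at least two low components. This proves Theorem~\ref{thm_B} when $L$ is a knot, and completes the proof of Corollary~\ref{cor_sphere}.
\end{remark}

\subsection{A cylinder between two low cores}

Call a curve \emph{small} if $g+e<\epsilon$. Here $\epsilon\in(0,1)$ is a constant independent of $u,K,n$, which is taken small enough for Claim~\ref{cl_small} and for subsection~\ref{ssec_end}. The same definition applies to holomorphic buildings and their sub-buildings, by adding $g$ and $e$ over the components.

\begin{claim}\label{cl_small}
A small curve or building has the following properties.
\begin{itemize}
\item[(a)] If all its ends are at covers of $\zeta_1$, it has zero area.
\item[(b)] It cannot have exactly one end.
\item[(c)] If it has exactly two ends and one is at a cover of $\zeta_1$, the other is not high.
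\end{itemize}
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl_small}]
In (a) we have $ag+e=d_1\tau$. By~\eqref{eq_slice1}, the integral vector $\sli_1$ equals $-e\,\bb_{1,n}+g\nu(\mu_1)\me_1$, which has length less than $1$. So it vanishes, and $g=e=0$.

In (b) the end is positive, and its period is the area. By (a) it is not at $\zeta_1$. Then $g$ is an integer by~\eqref{eq_slice}, so $g=0$. The period is therefore $e<t_0$, which is impossible.

In (c), the other end $\gamma$ satisfies $|E(\gamma)|\leq C\epsilon+o(1)<\delta t_0$ by~\eqref{eq_dE}. Now use~\eqref{eq_E}.
\end{proof}

Call a step \emph{bare} if $Z_i$ has an end at a low core $\zeta_j$ and $\cC_i$ does not contain the trivial cylinder over $\zeta_j$.

\begin{claim}\label{cl_bare}
At most $CH$ steps are bare.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl_bare}]
Fix $j$. Define $k_i^j$ and $x_i^j$ like $k_i$ and $x_i$, using the $j$-th tube. The sequence $x^j_i$ is non-decreasing, and varies by at most $CH$ between $i_-$ and $i_+$. Suppose that step $i$ is bare at $\zeta_j$. Then $x^j_{i-1}<x^j_i$.

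Choose a level of the $\R$-coordinate at which $Z_i$ misses $\R\times\zeta_j$. The part of $Z_i$ over a thin neighbourhood of $\zeta_j$ splits into a part above this level and a part below it. The upper part contains all positive ends at $\zeta_j$, of total multiplicity $k_i^j$, and no negative end. The computation of~\eqref{eq_slice}, applied to the two parts, gives a number $g^+\in[0,g_j(\cC_i)]$ with $g^+\equiv k^j_i\varphi_j$ modulo $1$. So $x_i^j-g^+$ is an integer in $[x_{i-1}^j,x_i^j]$. Each integer lies in at most two of these intervals of positive length.
\end{proof}

\begin{claim}\label{cl_cyl}
Some $Z_i$ is a small cylinder with one end at a cover of $\zeta_1$ and the other at a cover of a different low core.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl_cyl}]
Sum (U4) and~\eqref{eq_chern} over the steps. A Conley--Zehnder index differs from twice the rotation number by at most $1$. Moreover $\alpha_{i_\pm}$ contains at most $1+r_{i_\pm}/t_0$ distinct orbits, and $|R(\alpha_{i_\pm})|\leq Cr_{i_\pm}$. Claim~\ref{cl_segment} therefore gives
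\begin{equation}\label{eq_J0}
\sum_{i_-<i\leq i_+}\bigl(J_0(\cC_i)-2\bigr)\leq CH .
\end{equation}
By Claims~\ref{cl_segment} and~\ref{cl_bare}, all but $CH$ steps are small and not bare. Consider such a step. Since $0<g<1$, formula~\eqref{eq_slice} shows that $Z_i$ has an end at $\zeta_1$. This contributes weight at least $2$ in (U3). By Claim~\ref{cl_small}(a) there is also an end elsewhere. So $J_0\geq1$.

If $J_0=1$, then $Z_i$ is a cylinder whose second end has weight $1$. This end is not at a low core, because the step is not bare. It is not high, by Claim~\ref{cl_small}(c). So it is a satellite of a low component, and hence positive hyperbolic. The Fredholm index of $Z_i$ is then odd, contradicting (U1). Thus $J_0\geq2$.

All steps have $J_0\geq-1$. It now follows from~\eqref{eq_J0} that all but $CH$ steps are small, are not bare, and have $J_0=2$. By Claim~\ref{cl_other}, one of these has an end at another low core. The two cores contribute weight at least $2$ each. By (U3), the curve has genus zero and exactly two ends.
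\end{proof}

\subsection{End of the proof}\label{ssec_end}

Let $Z$ be the cylinder given by Claim~\ref{cl_cyl}.

\medskip\noindent{\it Case 1: $\theta_1=p/q$ is rational.} We show that this is impossible. Since $\gamma_1$ is isolated, there is a torus $\mathcal T=\{|z|=r\}$ around it that meets no periodic orbit of $\lambda$ of period at most $qT_1+3$.

We first check that there is $\epsilon_1>0$, independent of $u$ and $K$, with the following property for large $n$. Every holomorphic cylinder that meets $\R\times\mathcal T$, and whose positive ends have total action at most $qT_1+2$, satisfies $e\geq\epsilon_1$.

Otherwise there are such cylinders with $n\to\infty$ and $e\to0$. After translation they pass through points converging to $(0,x)$ with $x\in\mathcal T$. Let $s$ be the $\R$-coordinate. By Stokes' theorem, the integral of $ds\wedge\lambda'$ over the part with $|s|\leq1$ is at most $2(qT_1+2)$. So the areas are bounded on compact subsets of $(-1,1)\times N$. By target-local Gromov compactness~\cite{Fish}, a subsequence converges there to a holomorphic curve through $(0,x)$ with zero $d\lambda$-area. The limit contains the product of $(-1,1)$ with the trajectory of $x$, and this trajectory contains an embedded arc of length $qT_1+3$. This contradicts the bound on the integral.

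Assume $\epsilon<\min\{\epsilon_1,1/(8q)\}$. Let $l$ be the multiplicity of the end of $Z$ at $\zeta_1$. Since $0<g<1$, the coordinates of $\sli_1$ in the basis $\partial_{t'},\partial_{\vartheta'}$ are $(-l,-\lfloor l\varphi\rfloor)$ or $(l,\lceil l\varphi\rceil)$, according to the sign of the end. By (U2), $\sli_1$ is primitive. Its length is bounded in terms of $u$ and $K$, so
\[
(d\vartheta-\theta_1dt)(\sli_1)=g\,\nu(\mu_1)+o(1).
\]
The left side lies in $\frac1q\Z$, and the right side has absolute value less than $1/q$. Hence both vanish. We conclude that $\sli_1=\pm(q\lo_1+p\me_1)$ and $ag=o(1)$.

Now~\eqref{eq_slice1} gives $l\tau=qT_1+o(1)$. The positive ends of $Z$ have total action at most $l\tau+ag+e\leq qT_1+2$. But $Z$ connects two different tubes, so it meets $\R\times\mathcal T$. Then $e\geq\epsilon_1$, contradicting smallness.

\medskip\noindent{\it Case 2: $\theta_1$ is irrational.} By the choice of $\gamma_1$, all low components have irrational rotation number, so they have no satellites. We verify the hypotheses of (U5).

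Take a sequence in the component of $Z$ in the moduli space. By SFT compactness~\cite{BEHWZ}, a subsequence converges to a stable building of arithmetic genus zero with the same two ends. By~\eqref{eq_slice}, the numbers $g$ and $e$ depend only on the ends and the relative homology class. So this building and all its sub-buildings are small.

The components of the building form a tree. By Claim~\ref{cl_small}(b), no breaking orbit cuts off a sub-building without further ends, and no node separates the two ends. There are no other nodes, by exactness and stability. Hence the building is a chain of cylinders. By Claim~\ref{cl_small}(c), all orbits in the chain are covers of low cores, and so are elliptic.

Each non-trivial cylinder in the chain covers a somewhere injective curve. That curve is small, so it is not a plane. It is therefore a cylinder, and the covering is unbranched. Let $\psi,\psi'$ be the rotation numbers of its ends, with the sign reversed at a negative end, and let $c$ be its relative Chern number. Its $l$-fold cover has index
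\[
2\bigl(\lfloor l\psi\rfloor+\lfloor l\psi'\rfloor+lc+1\bigr).
\]
For $l=1$ this is positive by genericity, so $\lfloor\psi\rfloor+\lfloor\psi'\rfloor+c\geq0$. Hence the index is at least $2$ for every $l$. The indices in the chain add up to $2$. So there is exactly one non-trivial cylinder, and the sequence does not break.

Add the trivial cylinders of the step to any curve in the component, or to the limit. This gives a current of ECH index $2$ between generators, so the curve is embedded by (U1). Thus the component consists of embedded curves and is compact modulo translations. By (U2) and (U5), $Z$ projects to a global surface of section.

Suppose that $L$ has a component $\gamma_j$ other than the two low components determined by the ends of $Z$. The surface of section meets the core $\zeta_j$, so $g_j(Z)>0$. Since $d_j=0$, formula~\eqref{eq_slice} gives $g_j(Z)\geq1$, and hence $e(Z)\geq a_j$. This contradicts smallness if $\epsilon$ is less than $\frac12\min_{j\neq1}u_jT_j$. Therefore $L$ has exactly two components, and both are low. The proof of Theorem~\ref{thm_B} is complete. \qed

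\end{document}
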